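\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsthm,fullpage}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbf{H}^2}
\newcommand{\RP}{\mathbb{R}\mathbf{P}^1}
\newcommand{\PGL}{\mathbf{PGL}}
\newcommand{\PSL}{\mathbf{PSL}}
\newcommand{\PO}{\mathbf{PO}}
\newcommand{\PSO}{\mathbf{PSO}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Hit}{\mathrm{Hit}}
\newcommand{\UHit}{\mathrm{UHit}}
\newcommand{\QS}{\mathrm{QS}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\CR}{\mathrm{cr}}
\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\eps}{\varepsilon}
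\newcommand{\lra}{\longrightarrow}
\renewcommand{\phi}{\varphi}
\renewcommand{\rho}{\varrho}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\DeclareMathOperator*{\avg}{avg}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Hitchin components for arbitrary hyperbolic orbifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a split simple group of adjoint type and let $Y$ be any complete hyperbolic $2$-orbifold, possibly with cusps or of infinite type. We prove that the Hitchin component of $Y$, defined by means of quasisymmetric positive curves, is homeomorphic to the Banach space of bounded holomorphic differentials on $Y$. For compact $Y$ this is the theorem of Alessandrini, Lee and Schaffhauser. For $Y=\HH$ it is a non-Abelian Hodge correspondence for the universal Hitchin component, and it answers a question of Riestenberg and Smillie. As an application, we obtain Anosov estimates for Hitchin representations that do not depend on the surface.
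\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Hitchin components}

Let $\fg$ be the split real form of a complex simple Lie algebra $\fg_\C$, with exponents $d_1,\dots,d_r$, and let $G$ be the group of real points of $G_\C=\mathrm{Int}(\fg_\C)$. Given a closed hyperbolic surface, Hitchin \cite{Hit} parameterized a component of its $G$-character variety by tuples of holomorphic differentials of degrees $d_1+1,\dots,d_r+1$. Labourie \cite{Lab} and Fock and Goncharov \cite{FG} later found the geometry behind it: the representations in this component are those that admit an equivariant \emph{positive curve} from the circle to the flag variety. Alessandrini, Lee and Schaffhauser \cite{ALS} carried the theory over to compact $2$-orbifolds. Their main theorem says that the Hitchin component of such an orbifold is a ball, and gives its dimension. The proof passes to a finite cover by a closed surface, so it depends on compactness.

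For $G=\PGL(2,\R)$, compactness is not needed. By the work of Wan \cite{Wan} and Markovic's solution of the Schoen conjecture \cite{Mar} (see also Benoist and Hulin \cite{BH17}), quasisymmetric homeomorphisms of the circle correspond to bounded quadratic differentials on the hyperbolic plane $\HH$. For $G=\PGL(n,\R)$, each side of this correspondence has been generalized separately. Li and Mochizuki \cite{LM} attached a harmonic map to every tuple of bounded differentials. Riestenberg and Smillie \cite{RS} attached one to every quasisymmetric positive curve, and called the space of these curves the \emph{universal Hitchin component}. They raised the question of whether the two families of harmonic maps are the same \cite[Section 1.4]{RS}.

In this paper we show that they are, and we prove the analogous statement for every $G$. This removes the compactness assumption from the theorem of \cite{ALS} altogether.

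\subsection{Results in the non-compact case}

A positive quadruple of flags has $r$ cross ratios. A positive curve $\xi$ is \emph{quasisymmetric} if the logarithms of these cross ratios are bounded over the images under $\xi$ of all quadruples projectively equivalent to $(-1,0,1,\infty)$; the least bound is denoted by $\|\xi\|$. The set $\UHit(G)$ of such curves modulo $G$ is a metric space for the uniform distance between logarithmic cross ratios (Definition \ref{def:qs}). Let $\cB(\fg)$ be the Banach space of tuples $q=(q_1,\dots,q_r)$ of holomorphic differentials on $\HH$, of degrees $d_\alpha+1$, that are bounded in the hyperbolic metric. The group $\PGL(2,\R)=\mathrm{Isom}(\HH)$ acts on both spaces.

\begin{theorem}[Theorems \ref{thm:ext} and \ref{thm:type}, Section \ref{sec:proof}]\label{thm:main}
Every quasisymmetric positive curve $\xi$ has a canonical harmonic extension $u_\xi:\HH\lra G/K$, and the Higgs bundle of $u_\xi$ lies in the Hitchin section. Taking its differentials defines a $\PGL(2,\R)$-equivariant homeomorphism
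$$Q:\UHit(G)\overset{\simeq}{\lra}\cB(\fg).$$
Both $Q$ and $Q^{-1}$ are bounded and uniformly continuous on bounded sets.
\end{theorem}

Now let $Y=\Ga\backslash\HH$, where $\Ga$ is any discrete subgroup of $\PGL(2,\R)$. Its \emph{Hitchin component} $\Hit(Y,G)$ consists of the pairs formed by a representation $\rho:\Ga\lra G$ and a $\rho$-equivariant quasisymmetric positive curve, modulo $G$ (Definition \ref{def:hit}). Let $\cB_Y(\fg)\subset\cB(\fg)$ be the space of $\Ga$-invariant tuples.

\begin{theorem}[Section \ref{sec:proof}]\label{thm:orb}
For every complete hyperbolic $2$-orbifold $Y$, orientable or not, $\Hit(Y,G)$ is homeomorphic to the real Banach space $\cB_Y(\fg)$, and is therefore contractible.
\end{theorem}

If $Y$ has finite area, the curve is determined by the representation. We regard a cusp as a cone point or a corner reflector of order $\infty$, according as its group is cyclic or dihedral, and we write $|\overline Y|$ for the compact surface obtained from the underlying space of $Y$ by filling in the cusps. Put $O(d,m)=\lfloor d-\frac dm\rfloor$ for finite $m$, as in \cite{ALS}, and $O(d,\infty)=d-1$.

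\begin{theorem}[Propositions \ref{prop:lattice} and \ref{prop:dim}]\label{thm:finite}
Suppose that $Y=\Ga\backslash\HH$ has finite area, with cone points of orders $m_1,\dots,m_k\leq\infty$ and corner reflectors of orders $n_1,\dots,n_\ell\leq\infty$. Then $\Hit(Y,G)$ is the subspace of $\Hom(\Ga,G)/G$ formed by the representations that admit an equivariant positive curve and send parabolic elements to unipotent ones. It is an open ball of dimension
$$-\chi(|\overline Y|)\dim G+\sum_{\alpha=1}^r\Big(2\sum_{i=1}^kO(d_\alpha+1,m_i)+\sum_{j=1}^\ell O(d_\alpha+1,n_j)\Big).$$
\end{theorem}

For closed $Y$ this is the main theorem of \cite{ALS}. The case with boundary is reduced there to the closed case by turning the boundary into mirrors, so it is covered as well.

\begin{remark}
Some neighboring cases were known. For punctured surfaces and $\fg=\mathfrak{sl}(n,\R)$, the parabolic Hitchin section was constructed in \cite{BAG}. Positive representations of Fuchsian groups that are not cocompact are studied in \cite{FG,CZZ,FTWZ}. For conformal harmonic maps in rank two, correspondences of a similar kind were obtained by Benoist and Hulin \cite{BH14} using affine spheres, and by Labourie and Toulisse \cite{LT} using maximal surfaces. Bronstein, Davalo and Li \cite{BDL} prove Anosov estimates on the disk for certain cyclic Higgs bundles.
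\end{remark}

The heart of the proof of Theorem \ref{thm:main} is the following a priori estimate.

\begin{theorem}[Section \ref{sec:estimate}]\label{thm:proper}
For every $R$ there is $A=A(\fg,R)$ such that $\|Q(\xi)\|\leq R$ implies $\|\xi\|\leq A$.
\end{theorem}

To prove it, we measure the length of $\xi$ in the direction of each simple root, as seen from the points of the surface $u_\xi(\HH)$. Positivity bounds these lengths from above. Hitchin's equations force Busemann functions to increase on average along $u_\xi$. A maximum principle over dyadic intervals then bounds the lengths from below.

Several other steps adapt earlier work. The construction of $u_\xi$ in Section \ref{sec:ext} follows the method of \cite{RS}, and Propositions \ref{prop:bounds} and \ref{prop:unique} are versions for general $G$ of estimates in \cite{Sim,Li,LM}. We include proofs because we need all $G$ and uniform constants. The theorems of Hitchin and of Fock and Goncharov on closed surfaces are used as an input (Theorem \ref{thm:closed}).

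\subsection{Applications}

The first application is the answer to the question in \cite{RS}.

\begin{corollary}[Section \ref{sec:LM}]\label{cor:LM}
For $G=\PGL(n,\R)$, the harmonic maps that Li and Mochizuki attach to bounded differentials on $\HH$ are exactly the harmonic extensions of quasisymmetric positive curves.
\end{corollary}

The second has content already for closed surfaces, because the constants depend neither on the genus nor on the hyperbolic metric. Here $\vec d$ is the distance on $G/K$ with values in the Weyl chamber, and the $\alpha_j$ are the simple roots.

\begin{corollary}[Section \ref{sec:anosov}]\label{cor:anosov}
For every $R$ there are $c,C>0$, depending only on $\fg$ and $R$, with the following property. For every $Y$ and every $q\in\cB_Y(\fg)$ with $\|q\|\leq R$, the corresponding equivariant harmonic map $u$ satisfies
$$\alpha_j\big(\vec d(u(z),u(z'))\big)\geq c\,d(z,z')-C\qquad\text{for all }z,z'\in\HH\text{ and all }j.$$
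\end{corollary}

Finally, $Q$ matches the symmetric curves with the differentials that vanish at infinity (Corollary \ref{cor:little}).

\section{Hitchin components for non-compact orbifolds}

\subsection{Positive curves}

Fix a Cartan decomposition $\fg=\fk\oplus\fp$, with maximal compact subgroup $K<G$, and let $X=G/K$, with base point $o$. Fix a Cartan subspace $\fa\subset\fp$, with simple roots $\alpha_j$, root vectors $e_j$ and fundamental weights $\omega_j$. Each $\omega_j$ is a combination of all the $\alpha_k$ with positive coefficients; let $h_j$ be the sum of these coefficients. Since $2\omega_j-\alpha_j$ is a non-negative combination of the $\omega_k$, we have, for $H\in\fa$ and $\tau\in\R$:
\begin{equation}\label{eq:cartan}
\text{if }\omega_k(H)\leq\tau h_k\text{ for all }k\text{ and }\omega_j(H)\geq(\tau-\eps)h_j,\text{ then }\alpha_j(H)\geq\tau-2\eps h_j.
\end{equation}

The simple roots identify the centralizer $T$ of $\fa$ with $(\R^*)^r$, and $T\cap K$ with $\{\pm1\}^r$. Let $U$ and $U^-$ be the positive and negative unipotent subgroups and let $\cF=G/TU^-$ be the flag variety. Denote by $\zeta_+,\zeta_-\in\cF$ the flags fixed by $TU$ and $TU^-$. Every flag transverse to $g\zeta_+$ is $gn\zeta_-$ for a unique $n\in U$; we call this the \emph{chart} $g$. Put $x_j(t)=\exp(te_j)$, and let $\chi_j:U\lra\R$ be the homomorphism with $\chi_j(x_k(t))=t\delta_{jk}$.

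Let $N$ be the length of the longest element $w_0$ of the Weyl group. Let $U_{\geq0}$ be the monoid generated by the $x_j(t)$ with $t\geq0$. Let $U_{>0}$ be the set of products $x_{j_1}(t_1)\cdots x_{j_N}(t_N)$ with all $t_k>0$, where $(j_1,\dots,j_N)$ is a reduced word for $w_0$. Lusztig \cite[Sections 2 and 4]{Lus} proved that $U_{\geq0}$ is closed, and that a product of elements $x_j(t)$, $t>0$, lies in $U_{>0}$ as soon as its word has a reduced word for $w_0$ as a subword. We use the following consequences.
\begin{enumerate}
\item[(P1)] The function $\sum_j\chi_j$ is proper on $U_{\geq0}$. In the adjoint representation, $n=1+\sum_j\chi_j(n)e_j+O\big((\sum_j\chi_j(n))^2\big)$ as $n\to1$ in $U_{\geq0}$.
\item[(P2)] A product of $N$ elements of $U_{\geq0}$, on each of which all the $\chi_j$ are positive, lies in $U_{>0}$.
\end{enumerate}
A tuple of flags is \emph{positive} if it is $G$-equivalent to $(\zeta_+,\zeta_-,n_1\zeta_-,n_1n_2\zeta_-,\dots)$ with all $n_k\in U_{>0}$. Its flags are then pairwise transverse, and positivity is preserved by cyclic shifts, by reversal and by passing to subtuples \cite{FG}.

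\begin{definition}[Positive curve]
A \emph{positive curve} is a continuous map $\xi:\RP\lra\cF$ that sends cyclically ordered tuples to positive tuples. It is \emph{normalized} if $\xi(\infty)=\zeta_+$ and $\xi(t)=n(t)\zeta_-$ for $t\in\R$, with $n(0)=1$ and $\chi_j(n(1))=1$ for all $j$. The functions $\mu_j=\chi_j\circ n$ are then its \emph{coordinates}.
\end{definition}

For every positive curve $\xi$ there is a unique $\nu(\xi)\in G$ such that $\nu(\xi)^{-1}\xi$ is normalized, and it depends continuously on $\xi$. For a normalized curve, the \emph{increments} $n(t)^{-1}n(t')$, $t<t'$, lie in $U_{>0}$. Indeed, on any finite set containing $0$ and $1$ they do so up to conjugation by one element of $T$, and the normalization makes all $\alpha_j$ positive on that element. In particular, the $\mu_j$ are strictly increasing.

The next lemma expresses the tangency of positive curves to the canonical distribution of $\cF$; compare \cite[Section 7]{FG}.

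\begin{lemma}\label{lem:ode}
Consider the equation
\begin{equation}\label{eq:ode}
dn=n\sum_je_j\,d\mu_j,
\end{equation}
where the $\mu_j$ are continuous and strictly increasing, and $n$ is Lipschitz in the parameter $\sum_j\mu_j$.
\begin{enumerate}
\item A normalized positive curve satisfies \eqref{eq:ode}.
\item Every solution of \eqref{eq:ode} has its increments in $U_{>0}$. For a given initial value, it depends continuously on $(\mu_j)$ for locally uniform convergence.
\item If a positive curve equals $gn'\zeta_-$ on an interval $J\subset\RP$, then each $\mu_j'=\chi_j\circ n'$ is strictly monotone on $J$. After multiplying $g$ on the right by an element of $T\cap K$, the increments of $n'$ lie in $U_{>0}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from (P1) applied to the increments. In (2), an increment is a limit of products of elements $x_j(t)$ with $t>0$, so it lies in $U_{\geq0}$, and all the $\chi_j$ are positive on it. Now cut the interval into $N$ pieces and use (P2). Since $U$ is nilpotent, the solution is a finite sum of iterated Stieltjes integrals, which gives the continuity.

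For (3), we may assume that $J$ is a compact interval of $\R$ and that the curve $n\zeta_-$ is normalized. Write $g^{-1}n=n'b$ with $b:J\lra TU^-$. Then $n'^{-1}dn'=\Ad_b(n^{-1}dn)-db\,b^{-1}$. Projecting to the Lie algebra of $U$ along that of $TU^-$ gives
\begin{equation}\label{eq:chart}
dn'=n'\sum_je_j\,d\mu'_j,\qquad d\mu_j'=\alpha_j(b)\,d\mu_j .
\end{equation}
Each $\alpha_j(b)$ is continuous and nowhere zero. We make all the signs positive using $T\cap K$, and apply (2).
\end{proof}

For $\PGL(n,\R)$, a bound of the following kind is due to Saldanha, Shapiro and Shapiro \cite{SSS}. We give a short proof that works for every $G$.

\begin{lemma}\label{lem:count}
If $\xi$ is a positive curve and $\zeta\in\cF$, the number $z(\zeta)$ of points $t\in\R$ at which $\xi(t)$ is not transverse to $\zeta$ is less than $2^N$.
\end{lemma}

\begin{proof}
We have $z(\xi(\infty))=0$, and $\zeta$ is joined to $\xi(\infty)$ by a gallery of length at most $N$. It is therefore enough to prove $z(\zeta)+1\leq2(z(\zeta')+1)$ for adjacent flags $\zeta'=g\zeta_+$ and $\zeta=gx_j(c)\dot s_j\zeta_+$, where $\dot s_j$ represents a simple reflection. The subgroup $\ker\chi_j$ is normalized by $\dot s_j$, so a computation in rank one shows that $gn'\zeta_-$ is transverse to $\zeta$ if and only if $\chi_j(n')\neq c$. By Lemma \ref{lem:ode}(3), this fails at most once on each of the $z(\zeta')+1$ intervals of $\R$ on which $\xi$ is transverse to $\zeta'$.
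\end{proof}

\subsection{Lengths of positive curves}

The Iwasawa cocycle $\beta_\zeta(p,p')\in\fa$, for $\zeta\in\cF$ and $p,p'\in X$, is determined by $G$-invariance, by $\beta_\zeta(p,p'')=\beta_\zeta(p,p')+\beta_\zeta(p',p'')$, and by $\beta_{\zeta_-}(n^-e^Ho,o)=H$ for $n^-\in U^-$. It satisfies $|\beta_\zeta(p,p')|\leq d(p,p')$. Up to additive constants, the Busemann functions of $X$ are the functions $\omega\beta_\zeta(\cdot,o)$, where $\omega$ is a non-negative combination of the $\omega_j$ of norm $1$.

Let $V_j$ be the irreducible $\fg$-module of lowest weight $-\omega_j$, on which $G$ acts up to sign. Give it a $K$-invariant Euclidean norm for which $\fp$ acts symmetrically, and let $v_j$ be a unit lowest weight vector. Then
\begin{equation}\label{eq:busemann}
\omega_j\beta_{g\zeta_-}(g_1o,g_2o)=\log|g_1^{-1}gv_j|-\log|g_2^{-1}gv_j|.
\end{equation}

Given a positive curve $\xi$ and $p\in X$, define measures $\lambda_1^p,\dots,\lambda_r^p$ on $\RP$ by setting, wherever $\xi=gn'\zeta_-$,
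\begin{equation}\label{eq:length}
d\lambda_j^p(t)=e^{-\alpha_j\beta_{\xi(t)}(p,\,gn'(t)o)}\,|d\mu_j'(t)|.
\end{equation}
By \eqref{eq:chart}, this does not depend on the chart. Put $\lambda^p=\sum_j\lambda_j^p$, and note that
\begin{equation}\label{eq:conformal}
d\lambda_j^{p'}(t)=e^{-\alpha_j\beta_{\xi(t)}(p',p)}\,d\lambda_j^p(t).
\end{equation}

\begin{lemma}\label{lem:length}
Let $\xi$ be a positive curve and $J\subset\RP$ an interval. With constants independent of $\xi$ and $J$:
\begin{enumerate}
\item the length of $\xi(J)$ for a fixed $K$-invariant metric on $\cF$ is at most $C\lambda^o(J)$;
\item if $d(p,p')\leq s$, the oscillation of $t\mapsto\omega_j\beta_{\xi(t)}(p',p)$ on $J$ is at most $C(s)\lambda_j^p(J)$;
\item $\lambda^p(\RP)\leq C_0$ for all $p\in X$.
\end{enumerate}
\end{lemma}

\begin{proof}
For fixed $t$, choose $g_t=gn'(t)n^-e^H$ with $n^-\in U^-$ and $g_to=p$. Then $g_t\zeta_-=\xi(t)$ and $H=\beta_{\xi(t)}(p,gn'(t)o)$. So $g_t^{-1}$ sends the velocity of $\xi$ to $\sum_ke_k\,d\lambda_k^p\in T_{\zeta_-}\cF$. This proves (1). The function $\zeta\mapsto\omega_j\beta_\zeta(g_t^{-1}p',o)$ has differential bounded in terms of $s$. By \eqref{eq:busemann}, its derivative at $\zeta_-$ along $e_k$ vanishes for $k\neq j$, because $e_kv_j=0$. This proves (2).

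For (3), assume $p=o$ and cover $\cF$ by finitely many sets $g\Omega\zeta_-$ with $\Omega\subset U$ compact. On the preimage of such a set, $d\lambda_j^o\leq C|d\mu'_j|$ and $\mu'_j$ is bounded. By Lemmas \ref{lem:count} and \ref{lem:ode}(3), the domain of $\mu'_j$ in $\R$ consists of at most $2^N$ intervals, and $\mu'_j$ is monotone on each of them.
\end{proof}

The \emph{cross ratios} of a positive curve are the numbers $\CR_j(\xi)=-\mu_j(-1)>0$, computed after normalizing $\xi$. Thus $\CR_j(\xi)$ is the ratio of the $|d\mu'_j|$-measures of $[-1,0]$ and $[0,1]$, in any chart $g$ with $g\zeta_+=\xi(\infty)$. It is a continuous function of the values of $\xi$ at $-1,0,1,\infty$. For $\PGL(n,\R)$ these are, up to sign, the cross ratios of \cite{RS}.

\begin{lemma}\label{lem:nondeg}
Let $(\xi_k)$ be a sequence of positive curves. Suppose that, for every $j$ and every non-degenerate interval $J$, the lengths $\lambda_j^o(J)$ of the $\xi_k$ are bounded away from $0$. Then the sequences $\log\CR_j(\xi_k)$ are bounded.
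\end{lemma}

\begin{proof}
We may pass to subsequences. Call a compact interval $J\subset\RP$ \emph{tame} if $\xi_k(J)\subset g_k\Omega\zeta_-$ for some $g_k\in K$ and a fixed compact set $\Omega\subset U$. In the charts $g_k$, the measures $\lambda_j^o$ and $|d\mu_j'|$ are then uniformly comparable on $J$. We make two observations.

(a) If $t<t'$ lie in a tame interval, then $\xi_k(t)$ and $\xi_k(t')$ are uniformly transverse, meaning that they stay in a compact set of transverse pairs. Indeed, cut $[t,t']$ into $N$ pieces and choose signs as in Lemma \ref{lem:ode}(3). The increment over each piece stays in a compact subset of $U_{\geq0}$ on which all the $\chi_j$ are positive. By (P2), the increment over $[t,t']$ stays in a compact subset of $U_{>0}$.

(b) If $b\notin J$ and the images of the endpoints of $J$ are uniformly transverse to $\xi_k(b)$, then $J$ is tame, with $g_k\zeta_+=\xi_k(b)$. This follows from (P1) and the monotonicity of the $\mu'_j$.

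By Lemma \ref{lem:length}(1),(3) and the pigeonhole principle, along a subsequence there is a fixed interval $[a,c]\subset[2,3]$ whose images have diameter so small that it is tame. Pick $b\in(a,c)$. By (a) and (b), the complement of $(a,c)$ is tame. It contains $-1$, $1$ and $\infty$, so by (a) and (b) again, $[-1,1]$ is tame with $g_k\zeta_+=\xi_k(\infty)$. Hence $\CR_j(\xi_k)$ is comparable to $\lambda_j^o([-1,0])/\lambda_j^o([0,1])$, which is bounded above and below.
\end{proof}

\subsection{Quasisymmetric curves}

\begin{definition}[Universal Hitchin component]\label{def:qs}
For positive curves $\xi$ and $\eta$, put
$$\|\xi\|=\sup_{\ga,j}|\log\CR_j(\xi\circ\ga)|,\qquad\delta(\xi,\eta)=\sup_{\ga,j}|\log\CR_j(\xi\circ\ga)-\log\CR_j(\eta\circ\ga)|,$$
where $\ga$ runs over $\PGL(2,\R)$. The curve $\xi$ is \emph{quasisymmetric} if $\|\xi\|<\infty$. The space $\UHit(G)$ is the set of $G$-orbits of such curves, with the distance $\delta$.
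\end{definition}

We represent orbits by normalized curves, and write $\UHit_A=\{\|\xi\|\leq A\}$. Uniform convergence of normalized curves on $\RP$ will be called \emph{weak} convergence. We use the upper half-plane model of $\HH$. For $z=x+iy\in\HH$, let $a_z(t)=x+yt$ and let $\xi^z$ be the normalization of $\xi\circ a_z$. Its coordinates are
$$\mu_j^z(t)=\frac{\mu_j(x+yt)-\mu_j(x)}{\mu_j(x+y)-\mu_j(x)}.$$
The numbers $\CR_j(\xi^z)=-\mu_j^z(-1)$ determine $\mu_j$ on the dyadic rationals, so $\delta$ is indeed a distance.

Let $\QS_A$ be the set of increasing homeomorphisms $\mu$ of $\R$ that fix $0$ and $1$ and satisfy $|\log(-\mu^z(-1))|\leq A$ for all $z$. It is compact for locally uniform convergence, and $\bigcup_A\QS_A$ is the set of boundary values of the quasiconformal self-maps of $\HH$ fixing $0,1,\infty$ \cite{Ahl}. For $\mu\in\QS_A$ and $y>0$ we have $1+e^{-A}\leq\mu(2y)/\mu(y)\leq1+e^A$. Hence, with positive constants depending on $A$,
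\begin{equation}\label{eq:growth}
cs-C\leq\log\mu(e^s)\leq Cs+C\qquad(s\geq0).
\end{equation}
For $\PGL(n,\R)$, the next proposition should be compared with the study of quasisymmetric curves in \cite{RS}.

\begin{proposition}\label{prop:qs}
\begin{enumerate}
\item The coordinates give a bijection from $\UHit(G)$ to $(\bigcup_A\QS_A)^r$. Each $\UHit_A$ is weakly compact.
\item Let $\xi_k,\eta_k\in\UHit_A$ with $\delta(\xi_k,\eta_k)\to0$, and let $\ga_k\in\PGL(2,\R)$. Then $\xi_k\circ\ga_k$ and $\eta_k\circ\ga_k$ have a common weak limit along a subsequence.
\item The metric space $\UHit(G)$ is path connected.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) A curve in $\UHit_A$ has its coordinates in $\QS_A$, and is determined by them. Conversely, let $\mu\in\QS_A^r$. Solve \eqref{eq:ode} with $n(0)=1$, and put $\xi_\mu=n\zeta_-$ and $\xi_\mu(\infty)=\zeta_+$. By Lemma \ref{lem:ode}(2), $\xi_\mu$ sends cyclically ordered tuples to positive tuples. For $y>0$ we have $\xi_\mu(\pm y)=e^{H}\xi_{\mu^{iy}}(\pm1)$, where $\alpha_j(H)=\log\mu_j(y)$. The flags $\xi_{\mu'}(\pm1)$, for $\mu'\in\QS_A^r$, form a compact set of flags transverse to $\zeta_-$. By \eqref{eq:growth}, $\xi_\mu(\pm y)\to\zeta_+$ as $y\to\infty$, uniformly in $\mu$. So $\xi_\mu$ is a positive curve, and $\mu\mapsto\xi_\mu$ is weakly continuous on $\QS_A^r$.

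Every $\ga$ can be written $a_z\vartheta$ with $\vartheta\in\PO(2)$, and $\CR_j(\xi_\mu\circ\ga)=\CR_j(\xi_{\mu^z}\circ\vartheta)$. By compactness of $\QS_A^r\times\PO(2)$, $\|\xi_\mu\|$ is bounded in terms of $A$. Finally, $\UHit_A$ is a weakly closed subset of the image of $\QS_A^r$.

(2) Subsequential limits $\xi$ and $\eta$ exist by (1), and $\CR_j(\xi\circ\ga)=\CR_j(\eta\circ\ga)$ for all $\ga$ and $j$.

(3) Extend each coordinate of $\xi$ quasiconformally and multiply its Beltrami coefficient by $s\in[0,1]$. This gives a bounded family $\xi_s$ joining $\xi$ to the curve with coordinates $\mu_j(t)=t$. If $s_k\to s$ and $z_k\in\HH$, the coordinates of $\xi_{s_k}^{z_k}$ and $\xi_s^{z_k}$ differ by composition with normalized quasiconformal maps whose dilatations tend to $1$. So the two sequences have the same weak limits. Writing $\ga=a_z\vartheta$ as before, we conclude that $\delta(\xi_{s_k},\xi_s)\to0$.
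\end{proof}

\begin{definition}[Hitchin component]\label{def:hit}
Let $\Ga<\PGL(2,\R)$ be discrete and let $Y=\Ga\backslash\HH$. Then $\Hit(Y,G)$ is the fixed locus of $\Ga$ in $\UHit(G)$.
\end{definition}

A positive curve has trivial stabilizer in $G$. So its class is fixed by $\Ga$ exactly when it is equivariant under a representation $\rho:\Ga\lra G$. For a normalized curve, $\rho(\ga)=\nu(\xi\circ\ga)$.

\section{Hitchin's equations on the hyperbolic plane}

We use the following standard facts on harmonic maps $u$ from domains of $\HH$ to $X$ (see \cite{SY}). The Dirichlet problem on a ball is solvable, and $u$ is real analytic. Convex functions pull back to subharmonic ones, $\Delta\,d(p,u)^2\geq2|du|^2$, and $\Delta|du|^2\geq-2|du|^2$. A bound on the diameter of the image of a unit ball bounds all derivatives at its center. The distance between two harmonic maps $u,u'$ is subharmonic. If it is a positive constant, then the unit vector field along $u$ pointing to $u'$ is parallel and commutes, as an element of $\fp$, with the image of $du$ \cite{SY79}.

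We also use the Omori--Yau principle: a $C^2$ function on $\HH$ that is bounded above has a maximizing sequence along which $\limsup\Delta\leq0$. Here $\Delta=4y^2\partial_z\partial_{\bar z}$.

\subsection{From positive curves to harmonic maps}\label{sec:ext}

For a quasisymmetric positive curve $\xi$, define a continuous map $f_\xi:\HH\lra X$ by $f_\xi(z)=\nu(\xi\circ a_z)\,o$. Clearly $f_{g\xi\circ a_z}=gf_\xi\circ a_z$.

\begin{lemma}\label{lem:f}
Let $\|\xi\|\leq A$. With constants depending only on $\fg$ and $A$:
\begin{enumerate}
\item $d(f_\xi(z),f_\xi(z'))\leq C(1+d(z,z'))$, and $d(f_{\xi\circ\ga},f_\xi\circ\ga)\leq C$ for all $\ga\in\PGL(2,\R)$.
\item For $s\geq0$, the point $f_\xi(\ga(e^si))$ is within distance $C$ of $\nu(\xi\circ\ga)e^Ho$, for some $H\in\fa$ with $cs-C\leq\alpha_j(H)\leq Cs+C$ for all $j$. In particular, any map at bounded distance from $f_\xi$ determines $\xi$.
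\item As $s\to\infty$, $\ \avg_{\partial B(z,s)}b\circ f_\xi-b(f_\xi(z))\to+\infty$, uniformly in $\xi$, in $z$ and in the Busemann function $b$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) holds because $(\eta,\ga)\mapsto\nu(\eta\circ\ga)$ is bounded when $\eta\in\UHit_A$ and $\ga$ stays in a compact set. If $\eta$ is normalized, then $f_\eta(e^si)=e^Ho$ with $\alpha_j(H)=\log\mu_j(e^s)$. With (1) and \eqref{eq:growth}, this gives the estimate in (2). It shows that the limit flag of $f_\xi$ along the ray $\ga(e^si)$ is $\nu(\xi\circ\ga)\zeta_+=\xi(\ga\infty)$, and this flag is not affected by bounded perturbations.

For (3), we may assume that $z=i$, that $\xi$ is normalized, and that $b=\omega_j\beta_\zeta(\cdot,o)$, where $\zeta=g\zeta_-$ and $g\in K$. Apply (2) to $\ga=\vartheta\in\PSO(2)$. By \eqref{eq:busemann},
$$b\big(f_\xi(\vartheta(e^si))\big)\geq cs-C+\log\big|\langle\nu(\xi\circ\vartheta)^{-1}gv_j,v_j\rangle\big|.$$
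The absolute value on the right is a continuous function of $(\xi,g,\vartheta)$ on a compact space. It is non-zero when $\zeta$ is transverse to $\xi(\vartheta\infty)$, hence for all but finitely many $\vartheta$ by Lemma \ref{lem:count}. So for every $\eps>0$ it has a positive lower bound, uniform in $(\xi,g)$, outside a set of $\vartheta$ of normalized measure $\eps$. On that set we use $b\geq-C(1+s)$, which follows from (1). The average is then at least $((1-\eps)c-\eps C)s-C_\eps$, and we take $\eps$ small.
\end{proof}

For $\PGL(n,\R)$, the existence and uniqueness in the next theorem are due to Riestenberg and Smillie \cite{RS}. Lemma \ref{lem:f}(3) is a form of their stability condition, and the use of the Ptolemy inequality is theirs.

\begin{theorem}\label{thm:ext}
For every quasisymmetric positive curve $\xi$ there is a unique harmonic map $u_\xi:\HH\lra X$ at bounded distance from $f_\xi$. It satisfies $u_{g\xi\circ\ga}=gu_\xi\circ\ga$. On $\UHit_A$, the quantities $d(u_\xi,f_\xi)$ and $|du_\xi|$ are uniformly bounded, and $\xi\mapsto u_\xi$ is continuous from the weak topology to $C^\infty_{\mathrm{loc}}$.
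\end{theorem}

\begin{proof}
Write $f=f_\xi$. Let $p\in X$, and let $b$ be the Busemann function of a ray from $f(z)$ through $p$. Then $d(p,\cdot)-d(p,f(z))\geq b-b(f(z))$. By Lemma \ref{lem:f}(3), there is $s=s(A)$ such that
\begin{equation}\label{eq:stable}
\avg_{\partial B(z,s)}d(p,f)\geq d(p,f(z))+1\qquad\text{for all }z\text{ and }p.
\end{equation}
Let $u$ be the harmonic map on a large ball $B$ that agrees with $f$ on $\partial B$. Let $D=d(u(z_0),f(z_0))$ be the maximum of $d(u,f)$. We bound $D$ in terms of $A$.

Suppose first that $d(z_0,\partial B)\leq s+2$. The formula for the Poisson kernel shows that $\{w\in\partial B: d(z_0,w)\geq t\}$ has harmonic measure at most $Ce^{-t/2}$ from $z_0$. Since $d(f(z_0),u)$ is subharmonic, Lemma \ref{lem:f}(1) gives $D\leq C$.

Otherwise, $d(f(z_0),u)^2$ equals $D^2$ at $z_0$ and is at most $(D+C)^2$ on $B(z_0,s+2)$. By Green's formula, $\int_{B(z_0,s+1)}|du|^2\leq C(D+1)$. By the mean value inequality, $|du|\leq C\sqrt{D+1}$ on $B(z_0,s)$. For $w\in\partial B(z_0,s)$, write
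$$d(f(z_0),u(w))=D+a(w),\qquad d(u(z_0),f(w))=D+a'(w).$$
Then $|a|\leq C\sqrt{D+1}$ and $|a'|\leq C$. Moreover $\avg a\geq0$ by subharmonicity, and $\avg a'\geq1$ by \eqref{eq:stable}. The Ptolemy inequality, which holds in CAT(0) spaces, gives
$$(D+a)(D+a')\leq D\cdot d(u(w),f(w))+d(f(z_0),f(w))\,d(u(z_0),u(w))\leq D^2+C\sqrt{D+1}.$$
Averaging over $w$ yields $D\leq C\sqrt{D+1}$, so $D\leq C$. Letting $B$ exhaust $\HH$ and extracting a limit, we obtain $u_\xi$ with the stated bounds.

Suppose that $u\neq u'$ are two harmonic maps at bounded distance from $f_\xi$. Recenter along a maximizing sequence $z_k$ for $d(u,u')$, using $a_{z_k}$ and $\nu(\xi\circ a_{z_k})$, and extract a limit of $(\xi,u,u')$. In the limit, $d(u,u')$ attains its supremum and is therefore a positive constant. The resulting parallel vector field commutes with $du$. So it points to a fixed point at infinity, whose Busemann function $b$ has zero Hessian on the image of $du$. Then $b\circ u$ is harmonic, which contradicts Lemma \ref{lem:f}(3). Equivariance and continuity follow from uniqueness, Lemma \ref{lem:f}(1) and the uniform bounds.
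\end{proof}

\subsection{Harmonic maps of Hitchin type}

Let $u:\HH\lra X$ be harmonic. A \emph{frame} is a continuous map $F:\HH\lra G$ with $Fo=u$. It defines the Higgs field $\phi=F^{-1}\partial_zu:\HH\lra\fp_\C$. We give each $\fg_\C$-module a Hermitian form invariant under $\fk\oplus i\fp$, so that the complex conjugate of $\phi$ acts as its adjoint $\phi^*$. If $F$ is smooth, the $\fk$-part of $F^{-1}dF$ defines a unitary connection $\nabla$, and Hitchin's equations read $\nabla_{\bar z}\phi=0$ and $[\nabla_z,\nabla_{\bar z}]=-[\phi,\phi^*]$. Thus any nowhere vanishing function $\sigma$ with values in a module and with $\nabla_{\bar z}\sigma=0$ satisfies
\begin{equation}\label{eq:bochner}
\partial_z\partial_{\bar z}|\sigma|^2=|\nabla_z\sigma|^2+|\phi^*\sigma|^2-|\phi\sigma|^2,\qquad
\partial_z\partial_{\bar z}\log|\sigma|^2\geq\frac{|\phi^*\sigma|^2-|\phi\sigma|^2}{|\sigma|^2}\geq-\frac{|\phi\sigma\wedge\sigma|^2}{|\sigma|^4}.
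\end{equation}

Fix homogeneous generators $P_\alpha$ of $\R[\fg]^G$, of degrees $d_\alpha+1$. The \emph{differentials} of $u$ are the holomorphic differentials $q_\alpha\,dz^{d_\alpha+1}$, where $q_\alpha=P_\alpha(\phi)$. Put $\|q\|=\max_\alpha\sup y^{d_\alpha+1}|q_\alpha|$. The group $\PGL(2,\R)$ acts on $\cB(\fg)$ by pullback, followed by complex conjugation for elements that reverse the orientation. Let $Q(\xi)$ be the tuple of differentials of $u_\xi$. By Theorem \ref{thm:ext}, the map $Q:\UHit(G)\lra\cB(\fg)$ is equivariant. On each $\UHit_A$ it is bounded, and it takes weak convergence to locally uniform convergence.

The Cayley transform of a real principal triple gives $E\in\fp_\C$ and $Z\in i\fk$ such that $E,Z,E^*$ span a principal $\mathfrak{sl}(2,\C)$, with $[Z,E]=E$. Let $\fg^{(d)}\subset\fg_\C$ be the eigenspaces of $\ad_Z$. Put $\fb'=\bigoplus_{d\geq0}\fg^{(d)}$ and $U'=\exp\bigoplus_{d>0}\fg^{(d)}$, and let $\cS=E^*+\ker\ad_E$ be the Kostant slice. We need three facts.
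\begin{enumerate}
\item[(K1)] The elements of $\cS$ are regular, and $(P_\alpha):\cS\lra\C^r$ is an isomorphism \cite{Kos63}. We denote its inverse by $\mathbf s$.
\item[(K2)] The adjoint action gives an isomorphism $U'\times\cS\lra E^*+\fb'$ \cite[Theorem 1.2]{Kos78}.
\item[(K3)] The centralizer of a regular element of $\fp_\C$ lies in $\fp_\C$; in particular $\cS\subset\fp_\C$. Indeed, by \cite[Proposition 5]{KR}, the dimensions of its centralizers in $\fp_\C$ and in $\fk_\C$ differ by $\dim\fp-\dim\fk=r$.
\end{enumerate}
By (K1) and (K3), the adjoint action $K_\C\times\cS\lra\fp_\C$ has injective differential. Counting dimensions, it is a local biholomorphism.

\begin{definition}[Hitchin type]\label{def:type}
A Lipschitz harmonic map $u:\HH\lra X$ is \emph{of Hitchin type} if there is a continuous map $\kappa:\HH\lra K_\C$, with relatively compact image, such that $\Ad_\kappa^{-1}(y\phi)\in\cS$ everywhere.
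\end{definition}

This does not depend on the frame, and it is invariant under $u\mapsto gu\circ a_z$. If the frame is smooth, so is $\kappa$. Putting $\kappa_0=\kappa\,y^Z$, we get $\phi=\Ad_{\kappa_0}\mathbf s(q)$. The equation $\nabla_{\bar z}\phi=0$ says that $\kappa_0^{-1}\nabla_{\bar z}\kappa_0\in\fk_\C$ commutes with $\mathbf s(q)$, so $\nabla_{\bar z}\kappa_0=0$ by (K3). Definition \ref{def:type} therefore has a familiar meaning. The Higgs bundle of $u$ is Hitchin's bundle $\bigoplus_dK_{\HH}^d\otimes\fg^{(d)}$ with Higgs field $\mathbf s(q)dz$, the tuple $q$ is bounded, and the harmonic metric is uniformly comparable to the one induced by the hyperbolic metric.

\begin{proposition}\label{prop:bounds}
If $u$ is of Hitchin type and $\|q\|\leq R$, then $|du|\leq C(R)$ and $\kappa$ takes values in a compact set depending only on $R$. The set of such maps with $u(i)=o$ is compact in $C^\infty_{\mathrm{loc}}$.
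\end{proposition}

\begin{proof}
Put $\psi=y\phi$. Applying \eqref{eq:bochner} to $\sigma=\phi$ gives $\Delta\log|\psi|^2\geq4|[\psi,\psi^*]|^2/|\psi|^2-2$. By the Omori--Yau principle, there is $v\in\fp_\C$ with $|v|=\sup|\psi|$, $|[v,v^*]|\leq|v|$ and $|P_\alpha(v)|\leq R$. The last two conditions bound $|v|$ in terms of $R$. Otherwise $v/|v|$ would accumulate at a non-zero element that is both normal and nilpotent.

The centralizer of $Z$ is a Cartan subalgebra contained in $\fb'$. Denote its simple roots and fundamental weights by $\alpha_j'$ and $\omega_j'$, so that $\alpha'_j(Z)=1$ and $\omega_j'(Z)=h_j$. Write $\kappa=ke^Hn$ according to the corresponding Iwasawa decomposition of $G_\C$, with $k$ unitary and $n\in U'$. Let $v$ be a unit highest weight vector in the module of highest weight $\omega'_j$. Lift $\kappa_0$ to the simply connected group and put $\sigma=\kappa_0v$. We have $\mathbf s(q)v=E^*v$, and $E^*v\wedge v$ is a $U'$-invariant vector of weight $2\omega'_j-\alpha_j'$. Hence, with $c_j=|E^*v|>0$,
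$$\log|\sigma|=\omega'_j(H)+h_j\log y,\qquad |\psi\sigma\wedge\sigma|/|\sigma|^2=c_je^{-\alpha'_j(H)}.$$
The second identity gives $\alpha'_j(H)\geq-C(R)$. By \eqref{eq:bochner},
$$\Delta\,\omega'_j(H)\geq h_j-2c_j^2e^{-2\alpha'_j(H)}.$$
The number $\tau=\max_j\sup\omega'_j(H)/h_j$ is finite. For an index $j$ realizing it, the Omori--Yau principle and \eqref{eq:cartan} give $h_j\leq2c_j^2e^{-2\tau}$. So all the $\omega_j'(H)$ are bounded above, and $|H|\leq C(R)$. Finally, $\Ad_{ke^H}^{-1}\psi$ is bounded and lies in $\Ad_n\cS$, so $n$ is bounded by (K2).

For compactness, use the frames obtained by composing $u$ with a fixed smooth section of $G\lra X$. The maps $u$ subconverge in $C^\infty_{\mathrm{loc}}$. The maps $\kappa$ are locally equicontinuous, because $K_\C\times\cS\lra\fp_\C$ is a local diffeomorphism, so they subconverge too.
\end{proof}

\begin{proposition}\label{prop:unique}
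Two maps $u,u'$ of Hitchin type with the same differentials differ by an element of $G$.
\end{proposition}

\begin{proof}
Choose smooth frames $F,F'$, and view $g=\kappa'\kappa^{-1}=\kappa_0'\kappa_0^{-1}$ as a function with values in the $(\fg_\C\oplus\fg_\C)$-module $\mathrm{End}(\fg_\C)$. It is bounded, it satisfies $\nabla_{\bar z}g=0$, and it intertwines $\ad_\phi$ with $\ad_{\phi'}$. By \eqref{eq:bochner},
$$\partial_z\partial_{\bar z}|g|^2=|\nabla_zg|^2+|\ad_{\phi'^*}\circ g-g\circ\ad_{\phi^*}|^2.$$
Along an Omori--Yau sequence for $|g|^2$, the triple $(g,y\phi,y\phi')$ subconverges to some $(g_\infty,v,v')$ with $v$ regular, $g_\infty v=v'$ and $g_\infty v^*=v'^*$. Then $g_\infty^*g_\infty\in\exp(i\fk)$ fixes $v$, so its logarithm commutes with $v$ and vanishes by (K3). Hence $\sup|g|^2=\dim\fg$.

On the other hand $|\det g|=1$, so $|g|^2\geq\dim\fg$, with equality only if $g$ is unitary. Thus $g$ takes values in $K$, and $\nabla g=0$ by the displayed formula. The frames $F$ and $F'g$ then have the same Maurer--Cartan form.
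\end{proof}

\begin{proposition}\label{prop:drift}
For every $R$ there is $c>0$ such that, if $u$ is of Hitchin type and $\|q\|\leq R$, then $\int_{B(z,1)}\Delta(b\circ u)\geq c$ for every $z\in\HH$ and every Busemann function $b$.
\end{proposition}

\begin{proof}
By the compactness in Proposition \ref{prop:bounds} and by analyticity, it suffices to show that $b\circ u$ is not harmonic on $\HH$. Suppose that it is, and let $V:\HH\lra\fp$ be the gradient of $b$ along $u$. The Hessian of $b$ is the non-negative square root of $\ad_V^2|_\fp$, and it must vanish on the image of $du$. Thus $[V,\phi]=0$ and $\nabla V=0$.

It follows that $W=\Ad_{\kappa_0}^{-1}V$ is holomorphic and commutes with $\mathbf s(q)$. Since $\kappa$ is bounded and $|V|=1$, the component $W_d\in\fg^{(d)}$ satisfies $|W_d|\leq Cy^{-d}$. For $d<0$ it tends to $0$ on the real axis, so it vanishes by the reflection principle. The lowest non-zero component $W_d$ therefore has $d\geq0$, and it commutes with $E^*$. This is impossible, since $\ker\ad_{E^*}$ lies in the degrees $-d_\alpha<0$.
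\end{proof}

\subsection{From harmonic extensions to the Hitchin section}

The following theorem collects what we need about closed surfaces. Part (1) is due to Hitchin \cite{Hit}. Part (2) is due to Fock and Goncharov \cite[Theorems 1.15 and 7.2]{FG}; see also \cite{Lab,GLW}.

\begin{theorem}\label{thm:closed}
Let $\Ga<\PSL(2,\R)$ be a torsion-free cocompact lattice.
\begin{enumerate}
\item For every $\Ga$-invariant $q\in\cB(\fg)$, Hitchin's bundle with Higgs field $\mathbf s(q)dz$ is the Higgs bundle of a harmonic map $u:\HH\lra X$ that is equivariant under a Hitchin representation $\rho:\Ga\lra G$.
\item A representation $\Ga\lra G$ is Hitchin if and only if it admits an equivariant positive curve.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{lem:periodic}
For $\Ga$ and $q$ as in Theorem \ref{thm:closed}, there is $\xi\in\UHit(G)$ such that $u_\xi$ is of Hitchin type and $Q(\xi)=q$.
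\end{lemma}

\begin{proof}
Take $u$, $\rho$ and the curve $\xi$ from Theorem \ref{thm:closed}. Any two Hermitian metrics on a bundle over $\Ga\backslash\HH$ are comparable, so $u$ is of Hitchin type. The functions $\ga\mapsto\CR_j(\xi\circ\ga)$ are continuous on the compact space $\Ga\backslash\PGL(2,\R)$, so $\xi$ is quasisymmetric. By Lemma \ref{lem:f}(1), $f_\xi$ is $\rho$-equivariant up to a bounded error. It is thus at bounded distance from $u$, and $u=u_\xi$.
\end{proof}

\begin{theorem}\label{thm:type}
For every $\xi\in\UHit(G)$, the map $u_\xi$ is of Hitchin type.
\end{theorem}

\begin{proof}
The set of $\xi$ with this property is non-empty by Lemma \ref{lem:periodic}. A $\delta$-convergent sequence is bounded and weakly convergent, so the set is closed by Theorem \ref{thm:ext} and Proposition \ref{prop:bounds}. By Proposition \ref{prop:qs}(3), it remains to show that it is open.

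Fix a smooth section $\iota:X\lra G$, and give $u_\xi$ the frame $z\mapsto\nu(\xi\circ a_z)\,\iota(u_{\xi^z}(i))$. In this frame,
$$y\phi_\xi(z)=\Psi(\xi^z),\qquad\text{where }\Psi(\eta)=\iota(u_\eta(i))^{-1}\partial_zu_\eta(i).$$
The function $\Psi$ is weakly continuous on each $\UHit_A$. So if $\delta(\xi_k,\xi)\to0$, Proposition \ref{prop:qs}(2) shows that $y\phi_{\xi_k}\to y\phi_\xi$ uniformly on all of $\HH$.

Suppose that $u_\xi$ is of Hitchin type, with $\kappa$ as in Definition \ref{def:type}. Then $\Ad_\kappa^{-1}(y\phi_{\xi_k})$ is uniformly close to a compact subset of $\cS$. The map $(W,v)\mapsto\Ad_{\exp W}v$ is a diffeomorphism from a neighborhood of $\{0\}\times\cS$ in $\fk_\C\times\cS$ onto a neighborhood of $\cS$ in $\fp_\C$. For large $k$ we obtain a bounded continuous map $W_k:\HH\lra\fk_\C$ such that $\Ad_{\kappa\exp W_k}^{-1}(y\phi_{\xi_k})\in\cS$. So $u_{\xi_k}$ is of Hitchin type.
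\end{proof}

\section{Parameterization by bounded differentials}

\subsection{The a priori estimate}\label{sec:estimate}

For a compact interval $J=[x,x+y]\subset\R$, put $z_J=x+iy$ and $|J|=y$. We first turn Proposition \ref{prop:drift} into a statement about horizontal averages.

\begin{lemma}\label{lem:horizontal}
Let $w$ be a smooth $L$-Lipschitz subharmonic function on $\HH$ with $\int_{B(z,1)}\Delta w\geq c>0$ for all $z$. There are $c',C'>0$, depending only on $L$ and $c$, such that
$$\avg_{t\in J}\,w(t+ie^{-s}|J|)\geq w(z_J)+c's-C'\qquad\text{for all }J\text{ and all }s\geq0.$$
\end{lemma}

\begin{proof}
We may take $J=[0,1]$. Let $W(s)$ be the left-hand side. In the coordinates $x$ and $s=-\log y$ we have $\Delta=y^2\partial_x^2+\partial_s^2+\partial_s$. Hence
$$W''+W'\geq\int_0^1\Delta w\,dx-2Le^{-s},\qquad|W'|\leq L.$$
The measure $dx\,ds$ is $y$ times the hyperbolic area. For each integer $k\geq0$, the box $0\leq x\leq1$, $3k\leq s\leq3k+3$ contains at least $e^{3k}$ disjoint unit balls, and $y\geq e^{-3k-3}$ on it. So it contributes at least $ce^{-3}$ to $\iint\Delta w\,dx\,ds$. Integrating the inequality in $s$ proves the lemma.
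\end{proof}

\begin{proposition}\label{prop:lower}
For every $R$ there is $c>0$ such that, if $\xi$ is a quasisymmetric positive curve with $\|Q(\xi)\|\leq R$, then $\lambda_j^{u_\xi(z_J)}(J)\geq c$ for all $j$ and all non-degenerate compact intervals $J\subset\R$.
\end{proposition}

\begin{proof}
All constants below depend only on $\fg$ and $R$, and on the parameters indicated. By Theorem \ref{thm:type} and Proposition \ref{prop:bounds}, $u=u_\xi$ is $L$-Lipschitz with $L=L(R)$. Write $p_J=u(z_J)$, and define $\Lambda(J,p)\in\fa$ by
$$\alpha_j\Lambda(J,p)=\log\lambda_j^p(J)\qquad(j=1,\dots,r).$$
Each $\omega_j\Lambda(J,p)$ increases with $J$. By \eqref{eq:conformal} and Lemma \ref{lem:length}(2),
\begin{align}
|\omega_j\Lambda(J,p')-\omega_j\Lambda(J,p)|&\leq C_1\,d(p,p'),\label{eq:L1}\\
|\omega_j\Lambda(J,p')-\omega_j\Lambda(J,p)+\omega_j\beta_{\xi(t)}(p',p)|&\leq C_2\,\lambda^p(J)\qquad\text{if }t\in J\text{ and }d(p,p')\leq L.\label{eq:L2}
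\end{align}
By (P1) and \eqref{eq:length}, applied to $\xi^{z_J}$ on $[0,1]$, the vectors $\Lambda(J,f_\xi(z_J))$ are bounded. Since $u$ is at finite distance from $f_\xi$, the number
$$\tau=\sup_{J,j}\ \frac{-\omega_j\Lambda(J,p_J)}{h_j}$$
is finite. We will show that $\tau\leq C(R)$. This is enough, because $\alpha_k\Lambda\leq\log C_0$ for all $k$ by Lemma \ref{lem:length}(3), and $\omega_j$ is a positive combination of the $\alpha_k$.

Choose $J$ and $j$ with $\omega_j\Lambda(J,p_J)\leq(1-\tau)h_j$. Applying \eqref{eq:cartan} to $H=-\Lambda(J,p_J)$ gives
\begin{equation}\label{eq:small}
\lambda_j^{p_J}(J)\leq e^{2h_j-\tau}.
\end{equation}
For almost every $t\in J$, let $J_k=J_k(t)$ be the dyadic subinterval of $J$ of length $2^{-k}|J|$ that contains $t$, and put $p_k=p_{J_k}$. Then $p_0=p_J$ and $d(p_k,p_{k+1})\leq L$. Fix positive integers $M$ and $l$, to be chosen later. We estimate
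$$I=\avg_{t\in J}\ \omega_j\beta_{\xi(t)}(p_l,p_0)$$
from above and from below.

\emph{Upper bound.} We observe from $p_k$ the interval that lies $M$ generations further down. By monotonicity in the interval and by \eqref{eq:L2},
$$\omega_j\beta_{\xi(t)}(p_{k+1},p_k)\leq\omega_j\Lambda(J_{k+M},p_k)-\omega_j\Lambda(J_{k+1+M},p_{k+1})+C_2\,\lambda^{p_k}(J_{k+M}).$$
The point $p_k$ is the same for the $2^M$ intervals of generation $k+M$ inside a given interval of generation $k$. So Lemma \ref{lem:length}(3) gives $\avg_t\lambda^{p_k}(J_{k+M})\leq2^{-M}C_0$. Moreover $\omega_j\Lambda(J_M,p_0)\leq(1-\tau)h_j$ by the choice of $J$. By \eqref{eq:L1} and the definition of $\tau$, we have $\omega_j\Lambda(J_{l+M},p_l)\geq-\tau h_j-C_1LM$. Summing over $0\leq k<l$ and averaging, we obtain
\begin{equation}\label{eq:upper}
I\leq h_j+C_1LM+2^{-M}C_0C_2\,l.
\end{equation}

\emph{Lower bound.} Fix $t_0\in J$. By Lemma \ref{lem:length}(2) and \eqref{eq:small}, replacing the flag $\xi(t)$ by $\xi(t_0)$ in the definition of $I$ changes it by at most $C(l)e^{-\tau}$. The function $w=\omega_j\beta_{\xi(t_0)}(u(\cdot),p_0)$ satisfies the assumptions of Lemma \ref{lem:horizontal}, by Proposition \ref{prop:drift}. Since $z_{J_l(t)}$ is within distance $1$ of $t+i2^{-l}|J|$, we get
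\begin{equation}\label{eq:lower}
I\geq c_1l-C_3-C(l)e^{-\tau},\qquad\text{with }c_1>0.
\end{equation}

Choose $M$ so that $2^{-M}C_0C_2\leq c_1/2$, and then $l$ so that $c_1l/2\geq h_j+C_1LM+C_3+1$. Both choices depend only on $\fg$ and $R$. Now \eqref{eq:upper} and \eqref{eq:lower} give $C(l)e^{-\tau}\geq1$, which bounds $\tau$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:proper}]
Suppose that $\|Q(\xi_k)\|\leq R$ and $\|\xi_k\|\to\infty$. Replacing $\xi_k$ by $g_k\xi_k\circ\ga_k$, we may assume that $\max_j|\log\CR_j(\xi_k)|\to\infty$ and $u_{\xi_k}(i)=o$. The maps $u_{\xi_k}$ are uniformly Lipschitz, by Theorem \ref{thm:type} and Proposition \ref{prop:bounds}. By Proposition \ref{prop:lower} and \eqref{eq:conformal}, we have $\lambda_j^o(J)\geq ce^{-Cd(i,z_J)}$ for all $k$, $j$ and $J$. This contradicts Lemma \ref{lem:nondeg}.
\end{proof}

\subsection{The correspondence}\label{sec:proof}

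Call $q\in\cB(\fg)$ \emph{periodic} if it is invariant under some torsion-free cocompact lattice of $\PSL(2,\R)$.

\begin{lemma}\label{lem:poincare}
Every $q\in\cB(\fg)$ is a locally uniform limit of periodic tuples of norm at most $\|q\|+1$.
\end{lemma}

\begin{proof}
We work in the disk model. Pulling back by $z\mapsto sz$, with $s<1$ close to $1$, does not increase the norm. So we may assume that the pointwise norm of $q$ is at most $Ce^{-2d(0,z)}$, since all degrees are at least $2$. By residual finiteness, there are torsion-free cocompact lattices $\Ga_k$ such that the orbit $\Ga_k\cdot0$ is $k$-separated. Consider the Poincar\'e series $\sum_{\ga\in\Ga_k}\ga^*q$ at a point $z$. At most one term has $d(z,\ga^{-1}0)<k/2$. Comparing with the integral of $e^{-2d(z,\cdot)}$, we see that the norms of the other terms add up to $O(e^{-k/2})$, uniformly in $z$. Hence the series has norm at most $\|q\|+o(1)$, and it tends to $q$ locally uniformly.
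\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:orb}]
The first sentence of Theorem \ref{thm:main} is given by Theorems \ref{thm:ext} and \ref{thm:type}, and we already know that $Q$ is equivariant and bounded on bounded sets.

If $Q(\xi)=Q(\eta)$, then $u_\eta=gu_\xi$ for some $g\in G$, by Theorem \ref{thm:type} and Proposition \ref{prop:unique}. So $\eta=g\xi$ by Lemma \ref{lem:f}(2), and $Q$ is injective.

Given $q\in\cB(\fg)$, take periodic tuples $q^{(k)}\to q$ as in Lemma \ref{lem:poincare}. By Lemma \ref{lem:periodic}, $q^{(k)}=Q(\xi_k)$ for some $\xi_k$. By Theorem \ref{thm:proper}, the $\xi_k$ lie in a single $\UHit_A$. Any weak limit point $\xi$ satisfies $Q(\xi)=q$. So $Q$ is surjective, and $Q^{-1}$ is bounded on bounded sets by Theorem \ref{thm:proper}.

It remains to show that, for $\xi_k,\eta_k\in\UHit_A$, we have $\delta(\xi_k,\eta_k)\to0$ if and only if $\|Q(\xi_k)-Q(\eta_k)\|\to0$. Suppose that one of these two quantities tends to $0$ while the other stays above $\eps>0$. Both are invariant under $\PGL(2,\R)$. After composing with suitable $\ga_k$, we may assume that the supremum defining the large one exceeds $\eps$ at $\ga=1$ or at $z=i$, as the case may be. Extract weak limits $\xi$ and $\eta$. Then exactly one of the equalities $\xi=\eta$ and $Q(\xi)=Q(\eta)$ holds, which is absurd since $Q$ is injective.

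This proves Theorem \ref{thm:main}. Theorem \ref{thm:orb} follows by restricting $Q$ to the fixed loci of $\Ga$.
\end{proof}

\section{Orbifolds of finite area}

In this section $\Ga<\PGL(2,\R)$ is a lattice and $Y=\Ga\backslash\HH$.

\subsection{Bounded differentials}

\begin{proposition}\label{prop:dim}
The dimension of $\cB_Y(\fg)$ is given by the formula of Theorem \ref{thm:finite}.
\end{proposition}

\begin{proof}
We follow \cite[Section 5]{ALS}, allowing cusps. Assume first that $Y$ is orientable, and let $g$ be the genus of $|\overline Y|$. At a cone point of order $m$, a $d$-differential lifts holomorphically under $w\mapsto w^m$ if and only if its pole has order at most $O(d,m)$. At a cusp, $w^{-s}dw^d$ has hyperbolic norm comparable to $|w|^{d-s}\big|\log|w|\big|^d$. So boundedness means a pole of order at most $d-1=O(d,\infty)$.

Bounded invariant $d$-differentials are thus the holomorphic sections of a line bundle of degree $d(2g-2)+\sum_iO(d,m_i)$. Since $O(d,m)\geq(d-1)(1-\frac1m)$ for $2\leq m\leq\infty$, this degree is at least $2g-2+(d-1)\mathrm{Area}(Y)/2\pi$, which exceeds $2g-2$. By Riemann--Roch, the space of sections has real dimension $-\chi(|\overline Y|)(2d-1)+2\sum_iO(d,m_i)$.

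If $Y$ is not orientable, we take half of this number for its orientation double cover. That cover has twice the Euler characteristic, two points of order $m_i$ for each $i$, and one point of order $n_j$ for each $j$. To conclude, sum over $d=d_\alpha+1$ and use $\sum_\alpha(2d_\alpha+1)=\dim G$.
\end{proof}

\subsection{Hitchin representations of lattices}

Let $\Hom^+(\Ga,G)$ be the set of representations that admit an equivariant positive curve and send parabolic elements to unipotent ones. Quasisymmetry is not assumed here.

\begin{proposition}\label{prop:lattice}
The map $\xi\mapsto[\rho]$ is a homeomorphism from $\Hit(Y,G)$ onto $\Hom^+(\Ga,G)/G$. If $Y$ is closed, the latter is the Hitchin component of \cite{ALS}.
\end{proposition}

\begin{proof}
Let $\xi$ be a $\rho$-equivariant positive curve. If $\ga\in\Ga$ is hyperbolic, choose the projective coordinate so that $\ga(t)=st$ with $s>1$, and normalize $\xi$. Then $\rho(\ga)\in T$ and $\alpha_j(\rho(\ga))=\mu_j(s)>1$. So $\rho(\ga)$ is loxodromic, and $\xi$ sends the attracting point of $\ga$ to the attracting flag of $\rho(\ga)$. These points are dense, so $\rho$ determines $\xi$.

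If instead $\ga(t)=t+1$, then $\rho(\ga)=ng$ with $n\in U$ and $g\in T$, and $\mu_j(t+1)=\alpha_j(g)\mu_j(t)+1$. When $\xi$ is quasisymmetric, $\mu_j$ is onto $\R$. This affine map then has no fixed point, so $g=1$. Our map is therefore well defined and injective. It is continuous because $\rho(\ga)=\nu(\xi\circ\ga)$.

Now let $\rho_k\to\rho$ in $\Hom^+(\Ga,G)$, with curves $\xi_k$ and $\xi$. Attracting flags vary continuously, so $\xi_k\to\xi$ on a dense set. In the charts at two points of this set, the monotonicity of the coordinates and Lemma \ref{lem:ode}(2) show that the convergence is uniform. We claim that $\sup_k\|\xi_k\|<\infty$. If not, after reindexing there are a uniformly convergent sequence $\eta_k$ of these curves, possibly constant, and elements $\ga_k\in\PGL(2,\R)$, such that $\max_j|\log\CR_j(\eta_k\circ\ga_k)|\to\infty$.

By continuity, the $\ga_k$ leave every compact subset of $\Ga\backslash\PGL(2,\R)$. So we may assume that they go into one cusp, which we place at $\infty$ with $t\mapsto t+1$ in $\Ga$. Then $\ga_k=a_{z_k}\vartheta_k$, where $\mathrm{Im}\,z_k\to\infty$ and, along a subsequence, $\vartheta_k$ converges in $\PO(2)$. By unipotence, the coordinates of $\eta_k$ satisfy $\mu_j(t+1)=\mu_j(t)+1$, hence $|\mu_j(t)-t|\leq1$. So the coordinates of $\eta_k^{z_k}$ tend to the identity locally uniformly. Lemma \ref{lem:nondeg} then applies to $\eta_k^{z_k}\circ\vartheta_k$ and gives a contradiction.

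For a constant sequence, the claim shows that our map is onto. In general, it shows that $Q(\xi_k)\to Q(\xi)$ locally uniformly, hence in the finite-dimensional space $\cB_Y(\fg)$. By Theorem \ref{thm:main}, $\delta(\xi_k,\xi)\to0$. So the inverse map is continuous.

Finally, let $Y$ be closed and let $\Ga'\lhd\Ga$ be an orientable surface subgroup of finite index. By \cite[Section 2.4]{ALS}, $\rho$ is Hitchin in their sense if and only if $\rho|_{\Ga'}$ is Hitchin. By Theorem \ref{thm:closed}(2), this means that there is a $\Ga'$-equivariant positive curve $\xi$. For $\ga\in\Ga$, the curve $\rho(\ga)\xi\circ\ga^{-1}$ is another one, so it equals $\xi$, and $\xi$ is $\Ga$-equivariant.
\end{proof}

Together with Theorem \ref{thm:orb}, these two propositions prove Theorem \ref{thm:finite}.

\begin{example}
For $\Ga=\PSL(2,\Z)$, bounded invariant $d$-differentials are cusp forms of weight $2d$. So $\Hit(Y,\PGL(n,\R))$ is the direct sum of the spaces of cusp forms of weights $4,6,\dots,2n$. It is a point exactly when $n\leq5$. For $n=6$ it is the complex line spanned by the modular discriminant.
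\end{example}

\section{Applications}

\subsection{The harmonic maps of Li and Mochizuki}\label{sec:LM}

\begin{proof}[Proof of Corollary \ref{cor:LM}]
For each bounded tuple, the harmonic metric of \cite[Section 1.1]{LM} is compatible with the real structure and is uniformly comparable to the metric induced by the hyperbolic one. Their Higgs field $\phi$ is such that $y\phi$ is conjugate, by a bounded $K_\C$-valued map, to a bounded function with values in $(E^*+\fb')\cap\fp_\C$. By (K2), that function is conjugate into $\cS$ by a unique $U'$-valued map, which is bounded. By uniqueness, this map is fixed by the complexified Cartan involution, so it takes values in $K_\C$. Hence their harmonic maps are of Hitchin type.

Every bounded tuple occurs as the differentials of one of these maps. By Theorem \ref{thm:main} and Proposition \ref{prop:unique}, they are exactly the maps $u_\xi$. By Proposition \ref{prop:qs}(1), our notion of quasisymmetry agrees with that of \cite{RS}, which asks for control over all quadruples. By Lemma \ref{lem:f}(2), $u_\xi$ is the harmonic extension of $\xi$ in their sense.
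\end{proof}

\subsection{Uniform Anosov estimates}\label{sec:anosov}

\begin{proof}[Proof of Corollary \ref{cor:anosov}]
By Theorem \ref{thm:proper}, $u=u_\xi$ with $\|\xi\|\leq A(\fg,R)$. Any two points of $\HH$ at distance $s$ can be written $\ga(i)$ and $\ga(e^si)$. Apply Lemma \ref{lem:f}(2) and the bound on $d(u_\xi,f_\xi)$ from Theorem \ref{thm:ext}.
\end{proof}

Consequently, for every hyperbolic $\ga\in\Ga$, each simple root of the Jordan projection of $\rho(\ga)$ is at least $c(\fg,R)$ times the translation length of $\ga$.

\subsection{Symmetric curves}

Call $\xi\in\UHit(G)$ \emph{symmetric} if $\CR_j(\xi\circ\ga)\to1$ for all $j$ as $\ga\to\infty$ in $\PGL(2,\R)$.

\begin{corollary}\label{cor:little}
A curve $\xi\in\UHit(G)$ is symmetric if and only if the pointwise norm of $Q(\xi)$ tends to $0$ at infinity.
\end{corollary}

\begin{proof}
The class $\xi_0=Q^{-1}(0)$ is fixed by $\PGL(2,\R)$. Invariance under $t\mapsto-t$ shows that all its cross ratios equal $1$. Thus $\xi$ is symmetric if and only if $\xi_0$ is the only weak limit point of $\xi\circ\ga$ as $\ga\to\infty$. The map $Q$ is injective and weakly continuous on the compact set $\UHit_{\|\xi\|}$. So this condition means that $Q(\xi\circ\ga)\to0$ locally uniformly as $\ga\to\infty$, which is the stated decay.
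\end{proof}

\end{document}
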